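\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sprod}[2]{\langle {#1}, {#2} \rangle}
\newcommand{\norm}[1]{\lVert {#1} \rVert}
\newcommand{\sigmaE}{\sigma_{\mathrm{ess}}}

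\title[Eigenvalues and deficiency indices]{Eigenvalue distribution and deficiency indices of block Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary block Jacobi matrix with finite blocks we determine the number of eigenvalues in any interval, up to constants depending only on the block size, from the generalised eigenvectors at the centre of the interval. This characterises the essential spectrum, the discreteness of the spectrum and the membership of the resolvent in each Schatten class. The same holds for canonical systems of any size. We also show that every closed symmetric operator with finite deficiency indices and finite multiplicity is a block Jacobi matrix, and we disprove a self-adjointness criterion expected by \'Swiderski. Finally, we prove the range conjecture for the deficiency indices of ordinary differential expressions.
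\end{abstract}

\maketitle

\section{Introduction}

Fix $d \geq 1$, invertible $d \times d$ matrices $(a_k : k \geq 0)$ and Hermitian $d \times d$ matrices $(b_k : k \geq 0)$. For a sequence $u$ of vectors from $\CC^d$ put
\[
	(\calA u)_k = a_{k-1}^* u_{k-1} + b_k u_k + a_k u_{k+1}, \qquad k \geq 0,
\]
omitting the first term when $k=0$. The \emph{block Jacobi matrix} $A$ is the closure in $\ell^2(\NN;\CC^d)$ of $\calA$ acting on finitely supported sequences. It is symmetric, and its deficiency indices do not exceed $d$. A \emph{generalised eigenvector} for $\lambda$ is a non-zero sequence with $(\calA u)_k = \lambda u_k$ for all $k \geq 1$.

\'Swiderski \cite{Sw} found the asymptotics of generalised eigenvectors under bounded variation assumptions, and used them to locate the spectrum and to detect the failure of self-adjointness. Absolute continuity for such matrices was later obtained in \cite{MS}. The essential spectrum of some other classes is studied in \cite{KN}. Here we assume nothing about the entries and ask what the generalised eigenvectors at one real point determine. It turns out that their growth determines the distribution of all the eigenvalues, whereas their square summability does not decide self-adjointness.

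Fix $\lambda \in \RR$. Let $Y_k$ be the $d \times 2d$ matrices such that $u_k = Y_k w$ for the generalised eigenvector with $(u_0, a_0 u_1)^t = w$. Put $Y(x) = Y_{\lfloor x \rfloor}$ and
\begin{equation} \label{eq:G}
	G(p,q) = \int_p^q Y(x)^* Y(x) \, dx, \qquad
	J = \begin{pmatrix} 0 & -\Id \\ \Id & 0 \end{pmatrix}.
\end{equation}
We write $X[w] = \sprod{Xw}{w}$, so that $G(p,q)[w] = \sum_{p \leq k < q} \norm{u_k}^2$ for integers $p<q$. For non-negative matrices we define the \emph{parallel sum} $X_1 : X_2$ (see \cite{AD}) and the number $\rho(X)$ by
\[
	(X_1 : X_2)[w] = \min_{w_1 + w_2 = w} \big( X_1[w_1] + X_2[w_2] \big), \qquad
	\rho(X) = \norm{X^{1/2} J X^{1/2}}.
\]
If $X_1+X_2$ is invertible, then $X_1 : X_2 = X_1 (X_1+X_2)^{-1} X_2$. For a bounded interval $I = (p,q) \subset (0,\infty)$ set
\begin{equation} \label{eq:omega}
	\omega(I) = \omega(p,q) = \sup_{p \leq t \leq q} \rho\big( G(p,t) : G(t,q) \big).
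\end{equation}
Let $\kappa(r) \in \NN \cup \{\infty\}$ be the largest number of pairwise disjoint intervals with $\omega(I) > 1/r$. Our main result is the following.

\begin{theorem} \label{thm:A}
There is an absolute constant $c$ with the following property. Let $\tilde A$ be a self-adjoint extension of $A$ (possibly $A$ itself), with spectral measure $E$. Then for all $\lambda \in \RR$ and $r>0$
\[
	\kappa(r) \leq \dim \Ran E\big( (\lambda - r, \lambda + r) \big) \leq 4d \, \kappa(c d^3 r) + 2d.
\]
\end{theorem}

In particular, for every $0<s<\infty$ the resolvent of $\tilde A$ belongs to the Schatten class $\mathfrak{S}_s$ if and only if $\int_1^\infty \kappa(r) r^{-s-1} dr < \infty$. For the essential spectrum the answer is simpler. Let $P$ be the orthogonal projection onto the space of those $w$ for which $(Y_k w : k \geq 0)$ is square summable, let $Q = \Id - P$, and put
\[
	\Theta_k = \sum_{j \leq k} Q Y_j^* Y_j Q + \sum_{j \geq k} P Y_j^* Y_j P, \qquad
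	\theta = \limsup_{k \to \infty} \rho(\Theta_k).
\]

\begin{theorem} \label{thm:B}
For every self-adjoint extension $\tilde A$ of $A$
\[
	\frac{1}{c d^3 \theta} \leq \dist\big( \lambda, \sigmaE(\tilde A) \big) \leq \frac{16}{\theta}.
\]
Thus $\lambda \in \sigmaE(\tilde A)$ if and only if $\theta = \infty$, and the spectrum of $\tilde A$ is discrete if and only if $\theta = 0$.
\end{theorem}

Both theorems have counterparts, with the same proof, for canonical systems of any size (Remark~\ref{rem:can}). The closest earlier results concern $2 \times 2$ systems, which correspond to $d=1$. For these, Romanov and Woracek \cite{RW} characterised discreteness and the classes $\mathfrak{S}_s$ with $s>1$. This answered a question of de Branges and extended the criterion of Kac and Krein for strings. Remling and Scarbrough \cite{RS} estimated the distance to the essential spectrum. Langer, Reiffenstein and Woracek \cite{LRW} treated $0<s<2$ by estimating the Stieltjes transform of the counting function. Theorem~\ref{thm:A} estimates the counting function itself, whatever its growth, and appears to be new even for $d=1$. For real scalar coefficients the quantity under the supremum in \eqref{eq:omega} is
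\[
	\big( \det G(p,t) \det G(t,q) / \det G(p,q) \big)^{1/2}.
\]

We turn to self-adjointness. If $d=1$ and no generalised eigenvector for $\lambda = 0$ is square summable, then $A$ is self-adjoint. In \cite[Remark 2]{Sw} the same is expected for all block sizes. We disprove this by finding all the operators which are block Jacobi matrices. Recall that a closed, densely defined symmetric operator splits as $T = T_0 \oplus S$, where $S$ is self-adjoint and $T_0$ is \emph{simple}, that is, has no non-trivial self-adjoint summand. Let $n_\pm$ be the deficiency indices of $T$, and let $m \geq 0$ be the spectral multiplicity of $S$.

\begin{theorem} \label{thm:C}
Let $T$ be a closed, densely defined symmetric operator on a separable Hilbert space of infinite dimension.
\begin{enumerate}[(a)]
	\item $T$ is unitarily equivalent to a block Jacobi matrix with finite blocks if and only if $n_+$, $n_-$ and $m$ are finite. In this case every block size $d > n_+ + n_- + m$ is possible.
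	\item Let $T = -i\,d/dx$ with the domain $H^1_0(0,\infty)$. For every $d \geq 2$ the matrix can be chosen so that, for all real $\lambda$, no generalised eigenvector is square summable.
\end{enumerate}
\end{theorem}

The operator in (b) is not self-adjoint. Direct sums of its copies give counterexamples with blocks of infinite size too. Self-adjoint operators with simple spectrum were represented by Jacobi matrices by Stone \cite{St}. The case $n_\pm = d$ was studied by Hamburger \cite{Ha} and Krein \cite{Kr}. It is very rigid: for instance, the spectrum has to be discrete. Theorem~\ref{thm:C} shows that no such restriction remains when the blocks are larger.

Dyukarev \cite{Dy} determined which pairs $(n_+,n_-)$ occur for a given $d$. The corresponding question for differential operators is older. Consider a formally symmetric scalar differential expression of order $n \geq 2$ on $[0,\infty)$, with smooth complex coefficients and non-vanishing leading coefficient. It is classical that its deficiency indices in $L^2(0,\infty)$ either are $(n,n)$, which does occur, or satisfy
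\begin{equation} \label{eq:range}
	\lfloor n/2 \rfloor \leq \min(n_+, n_-), \qquad \lceil n/2 \rceil \leq \max(n_+, n_-) \leq n-1.
\end{equation}
The \emph{range conjecture} (see \cite{EM}) asserts that there are no other restrictions. McLeod \cite{Mc} gave an example of order four with unequal indices, Kogan and Rofe-Beketov \cite{KR} treated $|n_+ - n_-| \leq 1$, and Gilbert \cite{Gi} obtained any prescribed difference for sufficiently large orders. We know of no earlier proof of the full statement.

\begin{theorem} \label{thm:D}
For each $n \geq 2$, every pair of integers satisfying \eqref{eq:range} is the pair of deficiency indices of such an expression of order $n$.
\end{theorem}

Two difficulties arise in the proof of Theorem~\ref{thm:A}. First, a large Gram matrix may indicate either many eigenvalues or exponential growth in a spectral gap. The parallel sum separates these cases, because it discards growth in which the solutions that are small on the left and those that are small on the right span the whole space. Second, the argument needs a Hardy inequality with two non-commuting matrix weights, and the usual scalar proofs do not apply. We obtain it from a commutator estimate.

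We do not study spectral types. We do not claim that the factor $d^3$, or the block size in Theorem~\ref{thm:C}(a), is optimal. Example~\ref{ex:3} shows that for canonical systems some dependence on the size is necessary.

Sections~\ref{sec:prelim} and~\ref{sec:gen} reduce eigenvalue counting to a problem about a Volterra operator. The Hardy inequality is proved in Section~\ref{sec:hardy}. Sections~\ref{sec:count}--\ref{sec:ode} contain the proofs of Theorems~\ref{thm:A}--\ref{thm:D}, in this order, and Section~\ref{sec:ex} contains examples.

\section{Preliminaries} \label{sec:prelim}

We work in a more general setting. Let $J = -J^*$ be any $n \times n$ matrix, and let $Y$ be a locally square integrable matrix function on $[0,\infty)$ with $n$ columns. Define $G$, $\rho$, $\omega$ and $\kappa$ as in the introduction.

\subsection{Parallel sums}
Let $F_1, F_2$ be linear maps from $\CC^n$ into Hilbert spaces. If $F_i^* F_i \leq X$, then $F_i = C_i X^{1/2}$ for a contraction $C_i$. Hence
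\begin{equation} \label{eq:rho}
	F_1^* F_1 \leq X, \quad F_2^* F_2 \leq X \quad \Longrightarrow \quad \norm{F_1 J F_2^*} \leq \rho(X).
\end{equation}
In particular, $\rho$ is monotone. So is the parallel sum, and both are positively homogeneous. Therefore $\omega(I)$ increases with $I$, and
\begin{equation} \label{eq:small}
	\omega(p,q) \leq \rho(G(p,q)) \leq \norm{J} \norm{G(p,q)}.
\end{equation}
For $t<q$ and $\varepsilon>0$ we have $G(t,q') \geq (1-\varepsilon) G(t,q)$ when $q'<q$ is close to $q$. Thus
\begin{equation} \label{eq:left}
	\omega(p,q) = \sup_{q'<q} \omega(p,q').
\end{equation}

\subsection{The Volterra operator}
For a vector function $f \in L^2(0,\infty)$ put
\[
	s_f(x) = \int_0^x Y(y)^* f(y) \, dy, \qquad (Vf)(x) = Y(x) J s_f(x).
\]
We call $f$ \emph{admissible} on a bounded interval $I$ if it vanishes outside $I$ and $\int_I Y^* f = 0$. Then $Vf$ vanishes outside $I$ as well. Let $N(r)$ be the supremum of the dimensions of spaces of admissible functions on which $\norm{f} < r \norm{Vf}$ for all $f \neq 0$.

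The next lemma identifies $\omega(I)$ as the largest flux that an admissible function can produce.

\begin{lemma} \label{lem:flux}
Let $f,g$ be admissible on $(p,q)$, let $t \in [p,q]$, and put $\Pi_t = G(p,t) : G(t,q)$. Then
\begin{gather}
	\int_p^t \big( \sprod{Vf}{g} - \sprod{f}{Vg} \big) \, dx = \sprod{J s_f(t)}{s_g(t)}, \label{eq:green} \\
	|\sprod{J s_f(t)}{s_g(t)}| \leq \rho(\Pi_t) \norm{f} \norm{g}. \label{eq:flux}
\end{gather}
If $\rho(\Pi_t)>0$, then equality holds in \eqref{eq:flux} for some $f=g$ of norm one.
\end{lemma}
\begin{proof}
Formula \eqref{eq:green} follows by differentiating its right-hand side. If $w = w_1 + w_2$, then by admissibility
\[
	\sprod{s_f(t)}{w} = \int_p^t \sprod{f}{Y w_1} \, dx - \int_t^q \sprod{f}{Y w_2} \, dx.
\]
So $|\sprod{s_f(t)}{w}| \leq \norm{f} \, \Pi_t[w]^{1/2}$ for every $w$. This means that $s_f(t) = \Pi_t^{1/2} e$ with $|e| \leq \norm{f}$, and \eqref{eq:flux} follows.

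Now let $e$ be a unit eigenvector of the skew-Hermitian matrix $\Pi_t^{1/2} J \Pi_t^{1/2}$ whose eigenvalue has modulus $\rho(\Pi_t)>0$. Then $e = \Pi_t^{1/2} w$ for some $w$. The minimising decomposition $w = w_1 + w_2$ satisfies $G(p,t) w_1 = G(t,q) w_2 = \Pi_t w$. Put $f = Y w_1$ on $(p,t)$ and $f = -Y w_2$ on $(t,q)$. Then $f$ is admissible, $\norm{f}^2 = \Pi_t[w] = 1$ and $s_f(t) = \Pi_t^{1/2} e$.
\end{proof}

\section{Generalised eigenvectors and the counting function} \label{sec:gen}

In this section $Y$ and $J$ come from a block Jacobi matrix, as in \eqref{eq:G}, so $n=2d$.

\begin{proposition} \label{prop:red}
For every self-adjoint extension of $A$
\[
	N(r) \leq \dim \Ran E\big( (\lambda-r, \lambda+r) \big) \leq N(r) + 2d.
\]
\end{proposition}
\begin{proof}
The matrices $Z_k = \binom{Y_k}{a_k Y_{k+1}}$ satisfy $Z_0 = \Id$ and
\[
	Z_k = \begin{pmatrix} 0 & a_{k-1}^{-1} \\ -a_{k-1}^* & (\lambda - b_k) a_{k-1}^{-1} \end{pmatrix} Z_{k-1}.
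\]
The factor $M$ on the right obeys $M J M^* = J$. Hence $Z_k J Z_k^* = J$, and in particular
\begin{equation} \label{eq:wr}
	Y_k J Y_k^* = 0, \qquad a_k Y_{k+1} J Y_k^* = \Id.
\end{equation}
Let $f$ have bounded support and put $f_k = \int_k^{k+1} f$. By \eqref{eq:wr}, on $[k,k+1)$ the function $Vf$ is equal to the constant
\[
	u_k = Y_k J \sum_{j<k} Y_j^* f_j,
\]
and $u$ is the unique solution of $(\calA - \lambda) u = (f_k : k \geq 0)$ with $u_0=0$. Since $Z_k$ is invertible, $u$ has finite support exactly when $f$ is admissible. Averaging $f$ over the cells $[k,k+1)$ preserves $Vf$ and does not increase $\norm{f}$. Consequently, $N(r)$ is the supremum of the dimensions of spaces of finitely supported sequences with $u_0=0$ on which
\begin{equation} \label{eq:minmax}
	\norm{(\calA - \lambda) u} < r \norm{u} \qquad (u \neq 0).
\end{equation}

By the spectral theorem, $\dim \Ran E((\lambda-r,\lambda+r))$ is the analogous supremum over subspaces of $\Dom(\tilde A)$. This gives the first inequality. For the second, take a finite dimensional subspace of $\Dom(\tilde A)$ satisfying \eqref{eq:minmax}. Intersecting it with $\Dom(A)$ lowers the dimension by at most $d$. Approximating a basis by finitely supported sequences in the graph norm preserves the strict inequality. The condition $u_0=0$ costs at most $d$ further dimensions.
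\end{proof}

\begin{remark} \label{rem:can}
Consider a canonical system $y' = z J H(x) y$ on $[0,\infty)$, where $H \geq 0$ is a locally integrable $n \times n$ matrix function and $J=-J^*$ is invertible. Take $Y = H^{1/2}$, and identify $L^2(H)$ with the space of $f \in L^2$ such that $f(x) \in \Ran H(x)$. Projecting $f$ onto this space preserves $Vf$. The pairs $(Vf,f)$ with $f$ admissible form a core of the minimal relation, whose deficiency indices are at most $n$ (see \cite{LM}). The last paragraph of the proof therefore shows that, for every self-adjoint realisation, the spectral projection of $(-r,r)$ has rank between $N(r)$ and $N(r)+n$. So Theorems~\ref{thm:count} and~\ref{thm:ess} below describe the spectra of all such systems.
\end{remark}

\section{A Hardy inequality with matrix weights} \label{sec:hardy}

For kernels of the form $\alpha(x)\beta(y)$ with scalar $\alpha$ and $\beta$, the following lemma is Muckenhoupt's theorem \cite{Mu} with a worse constant. The proof borrows the relation between commutators and smooth operators from the Kato--Putnam theory \cite{Ka}.

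\begin{lemma} \label{lem:hardy}
Let $K$ be a Hilbert--Schmidt operator on vector functions in $L^2(p,q)$ whose kernel $K(x,y)$ vanishes for $y>x$. Suppose that for every $t \in (p,q)$ the corner $K_t = \mathbf{1}_{(t,q)} K \mathbf{1}_{(p,t)}$ has rank at most $n$ and norm at most $B$. Then $\norm{K} \leq 6\pi n B$.
\end{lemma}
\begin{proof}
Take unit vectors $f,g$ and put
\[
	\phi(x) = \int_p^x \Big( |f|^2 + |g|^2 + \frac{1}{q-p} \Big) dy,
\]
so that $\phi$ increases strictly from $0$ to $3$. Plancherel's theorem in the variable $\phi$ gives, for every $h \in L^2(p,q)$,
\[
	\int_\RR |\sprod{h}{e^{i\tau\phi} f}|^2 \, d\tau
	= 2\pi \int_p^q \frac{|\sprod{h(x)}{f(x)}|^2}{\phi'(x)} \, dx \leq 2\pi \norm{h}^2,
\]
and the same holds with $g$ in place of $f$. By the Schwarz inequality, for $\varepsilon>0$ the operator
\[
	Z = -i \int_0^\infty e^{-\varepsilon \tau} \sprod{\,\cdot\,}{e^{i\tau\phi} f} \, e^{i\tau\phi} g \, d\tau
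\]
has norm at most $2\pi$. Its kernel is $g(x) f(y)^* / (\phi(x) - \phi(y) + i\varepsilon)$. The trace norm of $K_t$ is at most $nB$, so $|\tr(K_t Z^*)| \leq 2\pi n B$. Integrating against $\phi'(t) \, dt$ we obtain
\[
	\bigg| \iint_{y<x} \sprod{K(x,y) f(y)}{g(x)} \,
	\frac{\phi(x) - \phi(y)}{\phi(x) - \phi(y) - i\varepsilon} \, dy \, dx \bigg| \leq 6\pi n B.
\]
As $\varepsilon \to 0$, the left-hand side tends to $|\sprod{Kf}{g}|$ by dominated convergence.
\end{proof}

\section{Counting eigenvalues} \label{sec:count}

\subsection{A Poincar\'e inequality}
We first bound $V$ on a subspace of controlled codimension, and then remove the exceptional directions.

\begin{lemma} \label{lem:sub}
For every $I=(p,q)$ there is a subspace $\calE \subset L^2(I)$ of codimension at most $2n^2$, consisting of admissible functions, such that
\[
	\norm{Vf} \leq 144 \pi n \, \omega(I) \norm{f} \qquad (f \in \calE).
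\]
\end{lemma}
\begin{proof}
The function $t \mapsto \tr\big( G(p,q)^{-1} G(p,t) \big)$, with the inverse taken on the range of $G(p,q)$, is continuous and non-decreasing, with values in $[0,n]$. Cut $I$ into at most $2n$ pieces on each of which it increases by at most $1/2$. Let $\calE$ consist of the functions whose restriction to every piece is admissible. It is enough to prove the estimate for $f$ admissible on a single piece $(p',q')$.

Put $L = G(p,p')$ and $R = G(q',q)$. By the choice of the pieces, $G(p',q') \leq \frac12 G(p,q)$, that is,
\[
	G(p',q') \leq L+R.
\]
Choose a basis of $\CC^n$ in which both forms $L$ and $R$ are diagonal. Let $P_1$ project onto the span of the basis vectors $e$ with $L[e] \leq R[e]$, along the remaining ones, and let $P_2 = \Id - P_1$. Then
\[
	(L+R)[P_1 w] \leq 2R[w], \qquad (L+R)[P_2 w] \leq 2L[w].
\]
Let $t \in [p',q']$ and $w = w_1 + w_2$. Since $P_1 w = w_1 - P_2 w_1 + P_1 w_2$, we have
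\begin{align*}
	G(p',t)[P_1 w] &\leq 3 G(p',t)[w_1] + 6L[w_1] + 6R[w_2] \\
	&\leq 6 \big( G(p,t)[w_1] + G(t,q)[w_2] \big).
\end{align*}
Minimising over the decompositions, and arguing symmetrically for $P_2$, we get
\begin{equation} \label{eq:dich}
	P_1^* G(p',t) P_1 \leq 6 \Pi_t, \qquad P_2^* G(t,q') P_2 \leq 6 \Pi_t,
\end{equation}
where $\Pi_t = G(p,t) : G(t,q)$.

On $L^2(p',q')$ we have $V = \sum_{i,j} K^{ij}$, where $K^{ij}$ has the kernel
\[
	\mathbf{1}_{y<x} \, Y(x) P_i J P_j^* Y(y)^*.
\]
All the corners of these operators have rank at most $n$. By \eqref{eq:rho} and \eqref{eq:dich}, the corners of $K^{11}$, $K^{22}$ and $K^{21}$ have norm at most $6\omega(I)$. Here we use \eqref{eq:dich} at $q'$ for $K^{11}$, at $p'$ for $K^{22}$, and at $t$ for the corner $K^{21}_t$. By Lemma~\ref{lem:hardy} each of these three operators has norm at most $36\pi n\, \omega(I)$. Finally, $K^{12} - (K^{21})^*$ has the kernel $Y(x) P_1 J P_2^* Y(y)^*$ on the whole square, so it annihilates admissible functions. Adding the four terms gives the estimate.
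\end{proof}

\begin{proposition} \label{prop:poincare}
Let $C_n = 1400 n^3$. The supremum of $\norm{Vf}$ over unit vectors $f$ admissible on $I$ lies between $\omega(I)$ and $C_n \omega(I)$.
\end{proposition}
\begin{proof}
Let $f$ be the extremal function from Lemma~\ref{lem:flux}. By \eqref{eq:green}, whose right-hand side vanishes at $t=q$, the number $\rho(\Pi_t)$ is at most $2\int_p^t |f| |Vf|$ and at most $2\int_t^q |f| |Vf|$. Hence $\rho(\Pi_t) \leq \norm{Vf}$, which gives the lower bound.

For the upper bound let $f$ be admissible with $\norm{Vf}=1$. Cut $I$ into $k = 2n^2+1$ intervals $I_j$ with $\int_{I_j} |Vf|^2 = 1/k$. Since $k$ exceeds the codimension of $\calE$, there are numbers $c_j$ with $\max_j |c_j| = 1$ such that
\[
	g = \sum_j c_j \mathbf{1}_{I_j} Vf \in \calE.
\]
Note that $\norm{g} \leq 1$. Choose $j$ with $|c_j|=1$, and apply \eqref{eq:green} and \eqref{eq:flux} at both ends of $I_j$. By Lemma~\ref{lem:sub},
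\[
	\frac1k = \bigg| \int_{I_j} \sprod{Vf}{g} \, dx \bigg|
	\leq 2\omega(I) \norm{f} + \norm{f} \norm{Vg}
	\leq (2 + 144\pi n) \, \omega(I) \norm{f}.
\]
It remains to note that $k (2+144\pi n) \leq C_n$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:A}}
The last step is a partition argument of a familiar kind; compare \cite{EEH, LRW}.

\begin{theorem} \label{thm:count}
For every $r>0$ we have $\kappa(r) \leq N(r) \leq 2n \, \kappa(C_n r)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:poincare}, each interval with $\omega(I)>1/r$ carries an admissible $f$ with $\norm{f} < r\norm{Vf}$. For disjoint intervals these functions are orthogonal, and so are their images under $V$. Hence $\kappa(r) \leq N(r)$.

Let $\calF$ be a finite dimensional space as in the definition of $N(r)$. All its elements are admissible on some $(0,\ell)$. Put $\delta = 1/(C_n r)$, $t_0=0$ and
\[
	t_{j+1} = \sup \{ t \in (t_j, \ell] : \omega(t_j,t) \leq \delta \}.
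\]
By \eqref{eq:small} we reach $t_k = \ell$ after finitely many steps, and by \eqref{eq:left} we have $\omega(t_j,t_{j+1}) \leq \delta$. Moreover, $\omega(t_j,t_{j+2}) > \delta$ for $j \leq k-2$. Taking even $j$ shows that $k-1 \leq 2\kappa(C_n r)$.

Suppose that $f \in \calF$ satisfies $s_f(t_j)=0$ for $0<j<k$. Then its restriction to each $(t_j,t_{j+1})$ is admissible, so $\norm{Vf} \leq \norm{f}/r$ by Proposition~\ref{prop:poincare}. This forces $f=0$. Therefore $\dim \calF \leq n(k-1)$.
\end{proof}

Theorem~\ref{thm:A} now follows from Proposition~\ref{prop:red} and Theorem~\ref{thm:count} with $n=2d$.

\section{The essential spectrum} \label{sec:ess}

Let $P$ be the orthogonal projection onto $\{ w : Yw \in L^2(0,\infty) \}$, let $Q = \Id - P$, and put
\[
	\Theta(t) = Q G(0,t) Q + \int_t^\infty (YP)^* YP \, dx, \qquad
	\vartheta = \limsup_{t \to \infty} \rho(\Theta(t)).
\]

\begin{theorem} \label{thm:ess}
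If $r < 1/(C_n \vartheta)$, then $N(r)<\infty$. If $r > 8/\vartheta$, then $N(r)=\infty$.
\end{theorem}
\begin{proof}
The decomposition $w = Qw + Pw$ shows that $G(p,t) : G(t,q) \leq \Theta(t)$. So if $C_n r \vartheta < 1$, then every interval with $\omega(I) > 1/(C_n r)$ meets a fixed bounded set. By \eqref{eq:small} their lengths are bounded below. Thus $\kappa(C_n r)<\infty$, and the first claim follows from Theorem~\ref{thm:count}.

For the second claim fix $p$, and write $\norm{\cdot}_I$ for the norm of $L^2(I)$. By monotonicity and compactness,
\begin{equation} \label{eq:grow}
	\norm{Yw}_{(p,q)} \to \infty \quad (q \to \infty)
\end{equation}
uniformly for unit vectors $w \in \Ran Q$. Given $\varepsilon>0$, choose $p'$ such that $\norm{Yv}_{(p',\infty)} \leq \varepsilon \norm{Yv}_{(p,\infty)}$ for all $v \in \Ran P$. For large $q$ we also have $\norm{Yw}_{(p,p')} \leq \varepsilon \norm{Yw}_{(p,q)}$ for all $w \in \Ran Q$. Splitting the integral at $p'$ gives
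\[
	|\sprod{G(p,q) v}{w}| \leq 2\varepsilon \norm{Yv}_{(p,\infty)} \norm{Yw}_{(p,q)}.
\]
Taking $\varepsilon$ small, we conclude that for all large $q$
\begin{equation} \label{eq:orth}
	G(p,q) \geq \frac12 \Big( Q G(p,q) Q + \int_p^\infty (YP)^* YP \, dx \Big).
\end{equation}

By \eqref{eq:grow} and \eqref{eq:orth}, $G(p,t) \geq \Theta(t)/4$ for all large $t$. The same two facts, with $t$ in place of $p$, give $G(t,q) \geq \Theta(t)/4$ for all large $q$. For such $t$ and $q$ we get $G(p,t) : G(t,q) \geq \Theta(t)/8$. Hence $\sup_q \omega(p,q) \geq \vartheta/8$ for every $p$. If $r>8/\vartheta$, this yields infinitely many disjoint intervals with $\omega(I)>1/r$, and so $N(r)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $k \leq t \leq k+1$ we have $\Theta(t) \leq \Theta_k \leq 2\Theta(k+\frac12)$. So $\theta/2 \leq \vartheta \leq \theta$, and it remains to combine Theorem~\ref{thm:ess} with Proposition~\ref{prop:red}.
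\end{proof}

\section{Symmetric operators as block Jacobi matrices} \label{sec:rep}

A block Jacobi matrix has $n_\pm \leq d$. It also has $m \leq d$, because the projections of the first $d$ basis vectors are cyclic for its self-adjoint part. So from now on we assume that $T = T_0 \oplus S$ acts on a space $\calK$ and that $\nu = n_+ + n_- + m$ is finite. Note that $\nu \geq 1$.

\subsection{Approximation by finitely generated modules}
Equip $\Dom(T^N)$ with the norm $\norm{f}_N = \norm{(T+i)^N f}$. These norms increase with $N$, and $\norm{Tf}_N \leq \norm{f}_{N+1}$. They make $\calD = \bigcap_N \Dom(T^N)$ a separable Fr\'echet space. We shall use twice the fact that a dense subspace has dense intersection with every closed subspace of finite codimension.

The map $(T+i)^N$ takes $\Dom(T^N)$ isometrically onto a closed subspace of finite codimension. Intersecting the latter with $\Dom(T)$, we see that $\Dom(T^{N+1})$ is dense in $\Dom(T^N)$. Successive approximation then shows that $\calD$ is dense in every $\Dom(T^N)$, as is known from \cite{Sch}.

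\begin{lemma} \label{lem:module}
Given finitely many vectors $f_j \in \calD$, an integer $N$ and $\varepsilon>0$, there are $g_1,\ldots,g_\nu \in \calD$ and polynomials $R_{jl}$ such that for all $j$
\[
	\Big\| f_j - \sum_{l=1}^\nu R_{jl}(T) g_l \Big\|_N < \varepsilon.
\]
\end{lemma}
\begin{proof}
We treat the two summands separately. The operator $S$ is a sum of $m$ multiplications by $x$ in spaces $L^2(\mu_l)$ with finite measures $\mu_l$. The polynomial multiples of $e^{-x^2}$ are dense in $L^2((1+x^2)^N \mu_l)$. So $m$ vectors suffice for $S$, and we may assume that $T$ is simple.

Put $\calF_L = \ker (T^*-i)^L (T^*+i)^L$. This is a finite dimensional subspace, invariant under $T^*$. Let $U$ be the Cayley transform of $T$. The domain of $U^{\pm L}$ is $\Ran (T \pm i)^L$. Its orthogonal complement is $\ker (T^* \mp i)^L$, because the latter is contained in it and has dimension $L n_\pm$. Hence $U$ is unitary on the orthogonal complement of $\calF = \bigcup_L \calF_L$. By simplicity, $\calF$ is dense.

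It follows that $\calF \cap \Ran (T+i)^N$ is dense in $\Ran (T+i)^N$. If $(T+i)^N f \in \calF_L$, then $f \in \calF_{L+N}$. So $\calF \cap \Dom(T^N)$ is dense in $\Dom(T^N)$. We may therefore replace the $f_j$ by elements of $\calF_L \cap \Dom(T^N)$ for some $L$.

Put $W_k = \calF_L \cap \Dom(T^k)$ and $\delta_k = \dim W_k$. A simple operator has no eigenvectors, so $T$ is injective and $W_k = \{0\}$ for large $k$. We have
\[
	W_{k+1} + T W_{k+1} \subset W_k, \qquad W_{k+1} \cap T W_{k+1} = T W_{k+2}.
\]
Choose a basis $B_k$ of a complement of $W_{k+1} + TW_{k+1}$ in $W_k$. It has $\delta_k - 2\delta_{k+1} + \delta_{k+2}$ elements. Altogether we have chosen $\delta_0 - \delta_1 \leq n_+ + n_-$ vectors. By downward induction, $W_N$ is spanned by the vectors $T^l g$ with $g \in B_k$ and $0 \leq l \leq k-N$. It remains to approximate each $g \in B_k$ by an element of $\calD$ in the norm $\norm{\cdot}_k$.
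\end{proof}

\subsection{The proof of Theorem~\ref{thm:C}}
The extra generator in the next proof plays the same role as in the Forster--Swan bound for the number of generators of a module.

\begin{proposition} \label{prop:generic}
Let $d>\nu$. For a residual set of $\varphi \in \calD^d$, the vectors $T^k \varphi_j$ $(k \geq 0$, $1 \leq j \leq d)$ are linearly independent and span a core of $T$.
\end{proposition}
\begin{proof}
Fix $\psi \in \calD$ and $\varepsilon>0$. The set of $\varphi$ for which the span in question contains a vector $\psi'$ with $\norm{\psi - \psi'}_1 < \varepsilon$ is open. We show that it is dense. By Lemma~\ref{lem:module} applied to $\varphi_1,\ldots,\varphi_d,\psi$, we may assume that $\varphi = R(T) g$, where $g \in \calD^\nu$ and $R$ is a $d \times \nu$ polynomial matrix, and that a suitable $\psi'$ is a polynomial combination of $g_1,\ldots,g_\nu$.

Consider the constant matrices $C$ such that $(R(z)+C)v = 0$ for some $z \in \CC$ and $v \neq 0$. If $v_l = 1$, then the $l$th column of $C$ is a polynomial function of $z$, of the other entries of $v$, and of the other columns of $C$. These are $\nu + d(\nu-1) < d\nu$ complex parameters. So such matrices form a null set, and there is an arbitrarily small $C$ for which $R(z)+C$ is injective for every $z$. By the Smith normal form, $R+C$ has a polynomial left inverse. Hence the span associated with $\varphi + Cg$ contains all polynomial combinations of the $g_l$, in particular $\psi'$. Letting $\psi$ and $\varepsilon$ run over countable dense sets, we find that the span is a core for a residual set of $\varphi$.

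Since $\dim \calK = \infty$, some component $f$ of such a $\varphi$ has linearly independent powers $T^k f$. Fix $K$. The vectors $T^k \varphi_j$ with $k<K$ are independent for the tuple $\varphi_j = T^{jK} f$. Their Gram determinant is continuous in $\varphi$, and it is a polynomial along every real line through this tuple. So it is non-zero on an open dense set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(a) Take $\varphi$ as in Proposition~\ref{prop:generic}. Let $\calK_k$ be the span of the vectors $T^l \varphi_j$ with $l \leq k$, and let $\calK_{-1} = \{0\}$. Choose orthonormal bases in the $d$-dimensional spaces $\calK_k \ominus \calK_{k-1}$. Since $T$ is symmetric and $\calK_{k+1} = \calK_k + T\calK_k$, the matrix of $T$ is block tridiagonal with invertible off-diagonal blocks. The finitely supported sequences form a core. So $T$ is a block Jacobi matrix.

(b) Here $\nu=1$, and $T^*$ has no real eigenvalues. A square summable generalised eigenvector for $\lambda \in \RR$ is a non-zero $u \in \Dom(T^*)$ with $(T^* - \lambda) u \in \calK_0$. After normalisation,
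\begin{equation} \label{eq:bad}
	(T^* - \lambda) u = \sum_{j=1}^d c_j \varphi_j, \qquad \sum_{j=1}^d |c_j|^2 = 1.
\end{equation}
For an integer $M \geq 1$ let $\mathcal{B}_M$ be the set of $\varphi \in \calD^d$ for which \eqref{eq:bad} has a solution with $\lambda \in [-M,M]$ and $\norm{u} \leq M$. It is closed, because the graph of $T^*$ is weakly closed. By Proposition~\ref{prop:generic} and Baire's theorem, it suffices to show that $\mathcal{B}_M$ has empty interior.

The space $C_c^\infty(0,\infty)$ is dense in $\calD$, so let the $\varphi_j$ belong to it. Fix $\chi \in C_c^\infty(0,1)$ of norm one and a large integer $R$. For integers $|l| \leq MR$ and $1 \leq j \leq d$ put
\[
	h_{lj}(x) = R^{-1/2} \chi\big( (x - x_{lj})/R \big) e^{ilx/R}.
\]
Choose the points $x_{lj}>0$ so that the supports of the $h_{lj}$ are disjoint from one another and from those of all the $\varphi_j$. Let $\varphi'_j = \varphi_j + R^{-3/4} \sum_l h_{lj}$. Then $\norm{\varphi_j' - \varphi_j}_N = O(R^{-1/4})$ for every $N$. Suppose that $\varphi' \in \mathcal{B}_M$. Pair \eqref{eq:bad} with $h_{lj}$, where $|c_j| \geq d^{-1/2}$ and $|\lambda - l/R| \leq 1/R$. This gives
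\[
	d^{-1/2} R^{-3/4} \leq |\sprod{u}{(T-\lambda) h_{lj}}| \leq M (1 + \norm{\chi'}) R^{-1},
\]
which is false for large $R$.
\end{proof}

\section{Deficiency indices of differential expressions} \label{sec:ode}

Let $D = -i\,d/dx$, $k_j = 2^j$ and $\Lambda(k) = \prod_{j=1}^n (k - k_j)$. We shall find smooth functions $v$ and $w$, with $v$ real and $w>0$, such that
\[
	L = w^{-1/2} \big( \Lambda(D) + v \big) w^{-1/2}
\]
has the required indices. The indices $n_\pm$ of $L$ are the numbers of linearly independent solutions in $L^2(w\,dx)$ of
\begin{equation} \label{eq:ode}
	\Lambda(D) y + v y = z w y, \qquad z = \pm i.
\end{equation}

Let $\Sigma = \diag(\operatorname{sgn} \Lambda'(k_j))$ and $J = i\Sigma$. The matrix $\Sigma$ has $\lceil n/2 \rceil$ positive and $\lfloor n/2 \rfloor$ negative entries. Let $Y(x)$ be the $2\pi$-periodic row with the entries $|\Lambda'(k_j)|^{-1/2} e^{i k_j x}$. The sum $\sum_j k_j^l / \Lambda'(k_j)$ equals $0$ for $0 \leq l \leq n-2$ and $1$ for $l = n-1$. Therefore $Y \Sigma Y^* = 0$, and the substitution $D^l y = (D^l Y) \xi$, $0 \leq l < n$, turns \eqref{eq:ode} into
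\begin{equation} \label{eq:sys}
	\xi' = (zw - v) J Y^* Y \xi.
\end{equation}
Since $\frac{d}{dx} \Sigma[\xi] = -2 (\operatorname{Im} z) \, w |y|^2$, we have $y \in L^2(w\,dx)$ if and only if $\Sigma[\xi(x)]$ is bounded.

For real $v$ and non-negative $w$ in $C_c^\infty(0,\infty)$, let $M_z$ be the transfer matrix of \eqref{eq:sys} across their supports. Let $\calS$ be the closure of the set of all pairs $(M_i, M_{-i})$. We write such a pair as a function of $z = \pm i$. By periodicity, concatenation multiplies the pairs, so $\calS$ is a closed semigroup.

\begin{lemma} \label{lem:control}
If $\Sigma_{jj}=1$ and $\Sigma_{ll}=-1$, then $\exp\big( zJ(e_j e_j^* + e_l e_l^*) \big)$ belongs to $\calS$.
\end{lemma}
\begin{proof}
Concentrating $v$ and $w$ near a point $x$ shows that
\begin{equation} \label{eq:kick}
	\exp\big( (zs - t) J Y(x)^* Y(x) \big) \in \calS \qquad (s \geq 0,\ t \in \RR).
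\end{equation}
By the Lie--Trotter product and commutator formulas, the matrices $X$ with $(e^{tX}, e^{tX}) \in \calS$ for all real $t$ form a real Lie algebra. It contains every $J Y(x)^* Y(x)$. The differences $k_j - k_l$, $j \neq l$, are distinct. Taking Fourier coefficients in $x$, we see that the algebra contains $JB$ for every Hermitian $B$ with zero diagonal. Commutators of these give the matrices $i(e_j e_j^* - e_l e_l^*)$. So the algebra contains $\mathfrak{su}(\Sigma)$. As $SU(\Sigma)$ is connected, $(U,U) \in \calS$ for every $U \in SU(\Sigma)$.

For such $U$ we have $U J \eta \eta^* U^{-1} = J \tilde\eta \tilde\eta^*$, where $\tilde\eta = (U^*)^{-1} \eta$. By Witt's theorem, $SU(\Sigma)$ acts transitively, up to a unimodular factor, on the non-zero vectors with $\Sigma[\eta]=0$. One such vector is $Y(x)^*$. Conjugating \eqref{eq:kick} with $t=0$, we get $\exp(zsJ\eta\eta^*) \in \calS$ for all $s \geq 0$ and all $\eta$ with $\Sigma[\eta]=0$. It remains to apply the product formula to $\eta = e_j + e_l$ and $\eta = e_j - e_l$.
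\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Changing the sign of $L$ interchanges the indices, so assume $n_+ \geq n_-$. By \eqref{eq:range} we can choose $n - n_- \geq 1$ positions where $\Sigma$ is positive and $n - n_+ \geq 1$ positions where it is negative. Multiplying the pairs from Lemma~\ref{lem:control}, we obtain $\exp(zJH) \in \calS$ for a diagonal matrix $H \geq 0$ which is positive exactly at these positions.

For each $k \geq 0$ choose functions $v$, $w$ whose transfer matrices are within $2^{-k}$ of $\exp(zJH)$. Place them on consecutive intervals $[x_k, x_{k+1}]$, where $x_0 = 0$ and each $x_k$ is a multiple of $2\pi$. Then add to $w$ a positive smooth function so small that the errors stay below $2^{1-k}$. For $z = \pm i$ the solutions of \eqref{eq:sys} satisfy
\[
	\xi(x_{k+1}) = (\Delta + R_k) \, \xi(x_k), \qquad \Delta = \exp(\mp \Sigma H), \qquad \sum_k \norm{R_k} < \infty.
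\]
Here $\Delta$ is a positive diagonal matrix and each $\Delta + R_k$ is invertible. By the discrete Levinson theorem \cite{BL}, such a system has a basis of solutions of the form $\Delta_{jj}^k (e_j + o(1))$, $1 \leq j \leq n$.

Exactly $n - n_\pm$ diagonal entries of $\Delta$ exceed $1$, and $\Sigma$ has a constant sign at their positions. So $\Sigma[\xi(x_k)]$ is unbounded if $\xi$ involves one of the corresponding basis solutions, and bounded otherwise. Since $\Sigma[\xi(x)]$ is monotone in $x$, equation \eqref{eq:ode} has exactly $n_\pm$ independent solutions in $L^2(w\,dx)$.
\end{proof}

\section{Examples} \label{sec:ex}

The first example covers the completely indeterminate matrices of \cite[Theorem 3]{Sw} with finite blocks. For scalar matrices of a similar type the exponent of convergence of the eigenvalues was found in \cite{BS}.

\begin{example}
Suppose that $\sum_k \norm{a_k}^{-1} < \infty$ and that for some real $\lambda$
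\[
	c_1 |w|^2 \leq \norm{a_k} \big( |Y_{k-1} w|^2 + |Y_k w|^2 \big) \leq c_2 |w|^2 \qquad (k \geq 1,\ w \in \CC^{2d}),
\]
with $c_1>0$. Then for large $r$ the number of eigenvalues of any self-adjoint extension in $(-r,r)$ is comparable to
\[
	F(r) = \sum_{k=0}^\infty \min\big( 1, r/\norm{a_k} \big).
\]
\end{example}
\begin{proof}
By \eqref{eq:wr} and \eqref{eq:small}, an interval with $\omega(I)>1/r$ is not contained in a single cell $[k,k+1]$, and the cells it meets contribute at least a fixed positive amount to $F(r)$. Each cell meets at most two such disjoint intervals. So $\kappa(r) \leq C F(r)$.

Conversely, consider the intervals $(k-1,k+1)$ with $k \geq 1$ of one parity, chosen to carry the larger part of $F(r)$. Merge consecutive ones into groups for which $\sum \min(1, r/\norm{a_k}) \in [1,2)$. The Gram matrix of a group is at least $(c_1/r) \Id$. So two adjacent groups form an interval with $\omega(I) \geq c_1/(2r)$, and $\kappa(3r/c_1) \geq F(r)/8 - C$. Since $F(r) \to \infty$ and $F(2r) \leq 2F(r)$, the claim follows from Theorem~\ref{thm:A}.
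\end{proof}

The next example is a matrix form of the Kac--Krein criterion, written directly in terms of the entries.

\begin{example}
Let $b_k \equiv 0$. Put $U_0 = \Id$, $U_{k+1} = -a_{2k+1}^{-1} a_{2k}^* U_k$ and $W_k = (U_k^* a_{2k})^{-1}$, and assume that $\sum_k \norm{U_k}^2 < \infty$. Then the self-adjoint extensions of $A$ have discrete spectrum if and only if
\[
	\lim_{k \to \infty} \bigg\| \Big( \sum_{j \geq k} U_j^* U_j \Big)^{1/2} \Big( \sum_{j < k} W_j^* W_j \Big)^{1/2} \bigg\| = 0.
\]
\end{example}
\begin{proof}
Self-adjoint extensions exist because $A$ is unitarily equivalent to $-A$. For $\lambda=0$ the recurrence and \eqref{eq:wr} give $Y_{2k} = (U_k, 0)$ and $Y_{2k+1} = (0, W_k)$. So $P = \Id \oplus P'$ and $\Theta_k$ is block diagonal, and we have $\rho(X_1 \oplus X_2) = \norm{X_1^{1/2} X_2^{1/2}}$. The sequence $(W_j P' : j \geq 0)$ is square summable and the first block of $\Theta_k$ tends to $0$. Hence $\rho(\Theta_{2k-1})$ and $\rho(\Theta_{2k})$ differ from the displayed norm by $o(1)$, and Theorem~\ref{thm:B} applies.
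\end{proof}

Finally, the constants have to depend on the size of the system.

\begin{example} \label{ex:3}
The constant $C_n$ in Theorem~\ref{thm:ess} must grow at least linearly with $n$.
\end{example}
\begin{proof}
Let $n=2d$, let $J$ be as in \eqref{eq:G}, and put $Y = \diag(\alpha,\beta)$, where $\alpha$ and $\beta$ are the rows with the entries $2^{j/2} e^{-2^j x}$ and $2^{j/2} e^{2^j x}$, $1 \leq j \leq d$. Then $\alpha(x) \beta(y)^* = h(x-y)$, where
\[
	h(x) = \sum_{j=1}^d 2^j e^{-2^j x} \leq \frac{C}{x} \quad (x>0), \qquad \int_0^\infty h(x) \, dx = d,
\]
with an absolute constant $C$. The number $\rho(\Theta(t))$ is the norm of the operator with the kernel $h(x-y)$, $y<t<x$. So $\vartheta \leq \pi C$ by Hilbert's inequality.

On the other hand, $V(0,f)^t = (-h * f, 0)^t$, where $h$ is extended by zero to negative arguments. Dilating a fixed finite dimensional subspace of $C_c^\infty(0,1)$ makes $\norm{h*f}/\norm{f}$ tend to $d$ uniformly on it. Admissibility imposes only $d$ conditions. Hence $N(r)=\infty$ for every $r>1/d$.
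\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} W. N. Anderson and R. J. Duffin, Series and parallel addition of matrices, \emph{J. Math. Anal. Appl.} 26 (1969).

\bibitem{BL} Z. Benzaid and D. A. Lutz, Asymptotic representation of solutions of perturbed systems of linear difference equations, \emph{Stud. Appl. Math.} 77 (1987).

\bibitem{BS} C. Berg and R. Szwarc, On the order of indeterminate moment problems, \emph{Adv. Math.} 250 (2014).

\bibitem{Dy} Yu. M. Dyukarev, Examples of block Jacobi matrices generating symmetric operators with arbitrary possible values of the deficiency numbers, \emph{Sb. Math.} 201 (2010).

\bibitem{EEH} D. E. Edmunds, W. D. Evans and D. J. Harris, Approximation numbers of certain Volterra integral operators, \emph{J. London Math. Soc.} 37 (1988).

\bibitem{EM} W. N. Everitt and L. Markus, \emph{Boundary value problems and symplectic algebra for ordinary differential and quasi-differential operators}, Amer. Math. Soc., 1999.

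\bibitem{Gi} R. C. Gilbert, A class of symmetric ordinary differential operators whose deficiency numbers differ by an integer, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 82 (1978).

\bibitem{Ha} H. L. Hamburger, Hermitian transformations of deficiency-index $(1,1)$, Jacobi matrices and undetermined moment problems, \emph{Amer. J. Math.} 66 (1944).

\bibitem{Ka} T. Kato, Smooth operators and commutators, \emph{Studia Math.} 31 (1968).

\bibitem{KR} V. I. Kogan and F. S. Rofe-Beketov, On the question of the deficiency indices of differential operators with complex coefficients, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 72 (1975).

\bibitem{Kr} M. G. Krein, Infinite $J$-matrices and a matrix moment problem, \emph{Dokl. Akad. Nauk SSSR} 69 (1949).

\bibitem{KN} S. Kupin and S. Naboko, On the instability of the essential spectrum for block Jacobi matrices, \emph{Constr. Approx.} 48 (2018).

\bibitem{LRW} M. Langer, J. Reiffenstein and H. Woracek, Eigenvalue distribution of canonical systems: trace class and sparse spectrum, preprint, 2024.

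\bibitem{LM} M. Lesch and M. Malamud, On the deficiency indices and self-adjointness of symmetric Hamiltonian systems, \emph{J. Differential Equations} 189 (2003).

\bibitem{Mc} J. B. McLeod, The number of integrable-square solutions of ordinary differential equations, \emph{Quart. J. Math.} 17 (1966).

\bibitem{MS} M. Moszy\'nski and G. \'Swiderski, Barrier nonsubordinacy and absolutely continuous spectrum of block Jacobi matrices, arXiv:2301.00204.

\bibitem{Mu} B. Muckenhoupt, Hardy's inequality with weights, \emph{Studia Math.} 44 (1972).

\bibitem{RS} C. Remling and K. Scarbrough, The essential spectrum of canonical systems, \emph{J. Approx. Theory} 254 (2020).

\bibitem{RW} R. Romanov and H. Woracek, Canonical systems with discrete spectrum, \emph{J. Funct. Anal.} 278 (2020).

\bibitem{Sch} K. Schm\"udgen, On domains of powers of closed symmetric operators, \emph{J. Operator Theory} 9 (1983).

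\bibitem{St} M. H. Stone, \emph{Linear transformations in Hilbert space and their applications to analysis}, Amer. Math. Soc., 1932.

\bibitem{Sw} G. \'Swiderski, Spectral properties of block Jacobi matrices, \emph{Constr. Approx.} 48 (2018).

\end{thebibliography}
\end{document}
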